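\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hmargin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\W}{\mathbb W}
\newcommand{\oE}{\overline{\mathbb E}}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fp}{\mathfrak p}
\newcommand{\ee}{\mathbf e}\newcommand{\bh}{\mathbf h}
\newcommand{\SO}{\mathrm{SO}}
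\newcommand{\nn}[1]{\lvert\!|\!| #1|\!|\!\rvert}

\begin{document}

\title[Odd, prime and polynomial dilates of spherical sets]{Odd, prime and polynomial dilates of spherical sets in colourings of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $d\ge3$, every finite colouring of $\R^d$ has a colour class containing congruent copies of almost all integer dilates of every finite spherical set with algebraic distance ratios. The dilation factor can be taken to be odd, prime, or a value of a given integer polynomial, and no measurability is assumed. This extends theorems of Davies and of Davies, McCarty and Pilipczuk on pairs of points, and determines exactly the algebraic configurations to which they extend in these dimensions. The proof rests on a seminorm estimate for multicorrelation sequences averaged over rotations. In the plane the result fails, but we prove that monochromatic triangles with odd side lengths always exist.
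\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Prescribed distances in colourings}
A basic problem of Euclidean Ramsey theory is to decide which distances must occur between two points of the same colour when $\R^d$ is partitioned into finitely many colour classes. If the classes are Lebesgue measurable and $d\ge2$, all large distances occur, by a theorem of Furstenberg, Katznelson and Weiss (\cite{FKW}). Arbitrary colourings can also exploit the arithmetic of the coordinates, and they are much harder to understand.

Solving a problem of Rosenfeld, Davies (\cite{D1}) proved that every finite colouring of the plane contains a monochromatic pair at an odd distance. Davies, McCarty and Pilipczuk (\cite{DMP}) obtained the same conclusion for prime distances, and for the values of any \emph{admissible} polynomial, by which we mean a non-constant polynomial in $\Z[n]$ with positive leading coefficient. More recently, spectral methods have been used to transfer results on pairs of points from measurable colourings to arbitrary ones (\cite{O1,D2,KKV}). For instance, by \cite[Theorem 1.3]{D2}, every finite colouring of $\R^4$ realizes all large distances whose square is rational.

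\subsection{From pairs to configurations}
Let $F\subseteq\R^d$ be finite. If $P$ is admissible and $P(0)=0$, the polynomial van der Waerden theorem (\cite{BL}) provides a monochromatic translate of some dilate $P(n)F$. Translates are not enough for $P(n)=2n+1$ or for the primes, because of congruence obstructions, so rotations have to be used. In \cite[Section 5]{DMP}, the authors consider extending their two theorems to congruent copies of dilates of $F$, and they find an obstruction for triples of points. This leaves the following question.

\begin{question}\label{q}
For which finite sets $F\subseteq\R^d$ does every finite colouring of $\R^d$ contain a monochromatic congruent copy of $nF$ with $n$ odd, with $n$ prime, or with $n$ a value of a given admissible polynomial?
\end{question}

Two neighbouring theories suggest that the relevant property is to be \emph{spherical}, i.e., contained in a sphere. In the first, the dimension may grow with the number of colours. There sphericity is necessary (\cite{E}), and a classification was given in \cite{O2}. In the second, one considers measurable sets of positive density. Bourgain (\cite{Bo}) showed that these contain all large dilates of any simplex with at most $d$ vertices, and Graham (\cite{Gr}) showed that no non-spherical set has this property (see \cite{Sp} for recent work on spherical sets).

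Neither theory applies to Question~\ref{q}, where the dimension is fixed and the colouring is arbitrary. The spectral methods used for pairs do not apply directly either, since correlations of three or more functions are not determined by spectral measures. In this article we answer Question~\ref{q} for every $d\ge3$ and every configuration with algebraic distance ratios. This includes all configurations with integer distances.

\section{Main results}

We now state our results, illustrate them with examples, and describe the method of proof.

\subsection{Dilates of spherical sets}
A finite set $F\subseteq\R^d$ with at least two points is \emph{algebraic} if the ratio of any two of its non-zero distances is an algebraic number. A set $A\subseteq\R^d$ is \emph{large} if $\mathsf m(A)>0$ for some translation invariant, finitely additive probability measure $\mathsf m$ defined on all subsets of $\R^d$.\footnote{Equivalently, $A$ has positive upper Banach density in $\R^d$ regarded as a discrete group.} Such measures exist, so every finite colouring has a large colour class.

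\begin{theorem}[Almost all dilates]\label{main}
Let $d\ge3$, let $A\subseteq\R^d$ be large, and let $F\subseteq\R^d$ be algebraic and spherical. For an admissible polynomial $P$, let $Z$ be the set of $n\in\N$ such that $A$ contains no congruent copy of $P(n)F$. Then $Z$ has upper Banach density zero, and the primes in $Z$ have relative density zero among all primes.
\end{theorem}

The set $F$ may span $\R^d$ and may have any number of points. In a finite colouring, one colour class works for all $F$ and $P$ at once. We deduce the following answer to Question~\ref{q}.

\begin{theorem}\label{char}
Let $d\ge3$ and let $F\subseteq\R^d$ be algebraic. The following are equivalent:
\begin{itemize}
\item[(i)] $F$ is spherical;
\item[(ii)] every finite colouring of $\R^d$ contains a monochromatic congruent copy of $nF$ for some odd $n$;
\item[(iii)] every finite colouring of $\R^d$ contains such a copy for some prime $n$;
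\item[(iv)] for each admissible $P$, every finite colouring of $\R^d$ contains such a copy for some positive $n\in P(\N)$.
\end{itemize}
\end{theorem}

\begin{example}
Every finite colouring of $\R^3$ contains the vertices of a regular tetrahedron, of a cube and of a regular dodecahedron, all in one colour and each with prime edge length. The edge lengths can instead be required to have the form $p^2+1$ with $p$ prime.
\end{example}

\begin{example}
The vertices of a unit regular tetrahedron together with its centre form a non-spherical set. Some finite colouring of $\R^3$ avoids all of its odd dilates and all of its prime dilates.
\end{example}

\subsection{The plane}
The assumption $d\ge3$ cannot be removed. Nevertheless, a planar result holds if the shape is allowed to vary.

\begin{theorem}\label{plane}
\begin{itemize}
\item[(i)] There is a $16$-colouring of $\R^2$ with no monochromatic isosceles right triangle whose legs have odd length.
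\item[(ii)] Every large subset of $\R^2$ contains three points with pairwise odd distances.
\end{itemize}
\end{theorem}

Part (ii), together with Theorem~\ref{main} for the regular simplex, gives the following extension of the odd distance theorem.

\begin{corollary}
For $d\ge2$, every finite colouring of $\R^d$ contains $d+1$ points of the same colour with pairwise odd distances.
\end{corollary}

Unless $16$ divides $d+2$, the space $\R^d$ does not even contain $d+2$ points with pairwise odd distances (\cite{GRS}).

\subsection{Strategy of the paper}\label{strategy}
Let $d\ge3$ and let $F=\{a_1,\dots,a_k\}$ be algebraic and spherical. The image of a large set under a similarity is large, so we may apply a similarity to $F$. We first scale so that all distances are algebraic. The Gram--Schmidt process then gives a congruent copy with algebraic coordinates. The centres of the spheres through this copy solve a linear system with algebraic coefficients, so one of them is algebraic, and we move it to the origin. Thus we may assume that
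\[
a_1,\dots,a_k\in V:=L^d,\qquad |a_1|=\dots=|a_k|,
\]
where $L\subseteq\R$ is a number field, which we enlarge so that $\sqrt7\in L$. We regard $V$ as a vector space over $\Q$, of dimension $D$. Let $E$ be the group of \emph{motions} $\theta\colon x\mapsto w+Rx$ with $w\in V$ and $R\in\SO_d(L)$.

Theorem~\ref{main} follows from an ergodic statement: after averaging over suitable motions, the multicorrelation sequence of $F$ is constant up to an error that is small in density.

\begin{theorem}\label{erg}
There are tuples $\Theta_J\in E^J$, $J\in\N$, with the following property. Let $(X,\mu,(T_z)_{z\in V})$ be a $V$-system, let $f\colon X\to[0,1]$ be measurable, and put
\[
c_J^f(n):=\E_{\theta\in\Theta_J}\int_X\prod_{i=1}^kT_{n\theta(a_i)}f\,d\mu .
\]
Then there is $\kappa\in[0,1]$ such that, for every admissible $P$,
\[
\lim_{J\to\infty}\ \limsup_{N-M\to\infty}\ \E_{M\le n<N}\bigl|c^f_J(P(n))-\kappa\bigr|^2=0 .
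\]
\end{theorem}

The constant $\kappa$ does not depend on $P$. Hence its positivity can be checked for $P(n)=n$, where the multidimensional Szemer\'edi theorem is available.

The proof has three steps, which follow the background material of Section~\ref{s:back}.
\begin{itemize}
\item[(I)] In Section~\ref{s:gen} we construct motions such that any fixed, sufficiently large number of them generate very fine lattices. Directions of very different $p$-adic sizes were used against congruence obstructions in \cite{D1}. We need a version for polynomial functions of every degree, and it comes from the unipotent subgroups of $p$-adic orthogonal groups. These exist only for $d\ge3$.
\item[(II)] In Section~\ref{s:pet} we bound the correlation for each motion by a box seminorm, and then concatenate these seminorms into a single seminorm of the divisible group $V$.
\item[(III)] In Section~\ref{s:nil} we replace $f$ by a function which, along orbits, comes from an adelic nilmanifold. We show that the corresponding polynomial orbits equidistribute in a nilmanifold that does not depend on $P$. Sphericity is used only in this step.
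\end{itemize}
The main results are deduced in Section~\ref{s:proofs}, and Section~\ref{s:future} lists some open problems.

\subsection{Notation}
We write $[N]=\{1,\dots,N\}$. The symbol $\E$ denotes the average over a finite set, multiset or tuple, and
\[
\oE_n a(n):=\limsup_{N-M\to\infty}\E_{M\le n<N}a(n).
\]
A \emph{$V$-system} is a measure preserving action $(T_z)_{z\in V}$ on a standard probability space $(X,\mu)$. We put $T_zf=f\circ T_z$ and $\Delta_zf=T_zf\cdot\overline f$. For a subgroup $H$, the $\sigma$-algebra of $H$-invariant sets is $\mathcal I(H)$. We fix an identification $V=\Q^D$ and set $\Lambda_m=\frac1{m!}\Z^D$. Polynomials on $V$ or on $E$ are always understood in terms of coordinates over $\Q$.

\section{Background material}\label{s:back}

\subsection{Box seminorms}
For $f\in L^\infty(\mu)$ and finite multisets $Q_1,\dots,Q_s$ in $V$, let
\[
\|f\|_{Q_1,\dots,Q_s}^{2^s}:=\E_{h_1\in Q_1-Q_1}\cdots\E_{h_s\in Q_s-Q_s}\int\Delta_{h_1}\cdots\Delta_{h_s}f\,d\mu,
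\]
where differences are counted with multiplicity. Let $H_1,\dots,H_s$ be finitely generated subgroups of $V$. Let $Q_i$ be the multiset of combinations of fixed generators of $H_i$ with integer coefficients in $[-N,N]$. As $N\to\infty$, the quantity $\|f\|_{Q_1,\dots,Q_s}$ tends to the \emph{box seminorm} $\nn f_{H_1,\dots,H_s}$, which can also be computed by iterated limits (\cite{H,TZ}). It is symmetric in the $H_i$ and at most $\|f\|_{L^{2^s}}$. It does not increase when some $H_i$ is enlarged, and it does not decrease when a group is appended.

For any finite multiset $Q$ in a subgroup $H$ and any $g\in L^2(\mu)$,
\begin{equation}\label{pos}
\E_{h\in Q-Q}\int\Delta_hg\,d\mu=\|\E_{q\in Q}T_qg\|_2^2\ge\|\E(g|\mathcal I(H))\|_2^2 .
\end{equation}
So replacing some of the groups $H_i$ by finite multisets in them can only increase the seminorm. For the diagonal action on $X\times X$ and any further group $H$, we have (\cite[Lemma 3.4]{DFKS})
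\begin{equation}\label{prod}
\nn{f\otimes\overline f}_{H_1,\dots,H_s}\le\nn f_{H_1,\dots,H_s,H}^2 .
\end{equation}
Finally, we define
\[
\nn f_s:=\lim_{m\to\infty}\nn f_{\Lambda_m,\dots,\Lambda_m}\qquad(s\text{ copies of }\Lambda_m).
\]
The sequence on the right is non-increasing. Its limit is a seminorm, is non-decreasing in $s$, and is unchanged when $f$ is lifted to an extension.

\subsection{Bessel's inequality}
We use the following form of the concatenation theorem of Tao and Ziegler.

\begin{proposition}\label{bessel}
For $r,s\in\N$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $I$ be a finite set, let $H_{i,l}$, $i\in I$, $l\in[s]$, be subgroups of $V$ with at most $r$ generators each, and let $f$ be a function bounded by $1$ on a $V$-system. Then
\[
\E_{i\in I}\nn f_{H_{i,1},\dots,H_{i,s}}\ge\varepsilon\quad\Longrightarrow\quad
\E_{i,i'\in I}\nn f_{(H_{i,l}+H_{i',l'})_{l,l'\in[s]}}\ge\delta .
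\]
\end{proposition}

\begin{proof}
By \cite[Theorem 1.24]{TZ}, there is a function $c$, depending only on $r$ and $s$ and tending to $0$ at $0$, such that for symmetric progressions $Q_{i,l}$ of rank at most $r$,
\[
\E_{i,i'}\|f\|_{(\delta Q_{i,l}+\delta Q_{i',l'})_{l,l'}}\le\delta\quad\Longrightarrow\quad\E_i\|f\|_{Q_{i,1},\dots,Q_{i,s}}\le c(\delta).
\]
Here $\delta Q$ is obtained by multiplying the side lengths of $Q$ by $\delta$. Choose $\delta$ with $c(\delta)<\varepsilon$, take progressions on the generators of the $H_{i,l}$, and let their side lengths tend to infinity.
\end{proof}

\subsection{Adelic nilmanifolds}
Let $\A=\R\times\A_f$ be the ring of adeles of $\Q$. Let $\ee$ be the character of $\A$ that is trivial on $\Q$ and on $\widehat\Z$ and equals $e^{2\pi ix}$ on $\R$. If $x\in\A\setminus\Q$, then $\ee(rx)\ne1$ for some $r\in\Q$.

All nilpotent Lie algebras below are finite dimensional over $\Q$. For such an algebra $\fg$ and a commutative $\Q$-algebra $B$, we regard $\fg_B:=\fg\otimes B$ as a group under the Baker--Campbell--Hausdorff product. We write $\fg=\fg^{(1)}\supseteq\fg^{(2)}\supseteq\cdots$ for the lower central series, and we put $Y(\fg):=\fg_\A/\fg$. The following facts are standard (see \cite{PR}).
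\begin{itemize}
\item[(A1)] $Y(\fg)$ is compact and metrizable, and $\fg_\A=(\fg_\R\times K)\cdot\fg$ for every open subgroup $K$ of $\fg_{\A_f}$.
\item[(A2)] If $\Gamma\subseteq\fg$ is a lattice of $\fg_\R$, its closure $K$ in $\fg_{\A_f}$ is compact and open, and $K\backslash Y(\fg)=\fg_\R/\Gamma$. With their Haar measures, these nilmanifolds have $Y(\fg)$ as inverse limit. Every nilmanifold of a connected, simply connected group arises in this way.
\end{itemize}
A \emph{character} of $\fg$ will mean a Lie algebra homomorphism $\fg\to\Q$.

\begin{lemma}\label{equi}
Let $\fh$ be a nilpotent Lie algebra, $\Psi\in C(Y(\fh))$, $b\in\N$ and $\varepsilon>0$. There is a finite set $\mathcal H$ of non-zero characters of $\fh$ such that, for every polynomial $h$ of degree at most $b$ with coefficients in $\fh_\A$, either
\[
\limsup_{N-M\to\infty}\Bigl|\E_{M\le n<N}\Psi(h(n))-\int\Psi\Bigr|\le\varepsilon,
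\]
or $n\mapsto\ee(\eta(h(n)))$ is constant on $\Z$ for some $\eta\in\mathcal H$.
\end{lemma}

\begin{proof}
By (A2) and uniform approximation, we may assume that $\Psi$ is a Lipschitz function on $K\backslash Y(\fh)=\fh_\R/\Gamma$. The space $\mathfrak q=\sum_j\fh^{(j)}\otimes\Q[n]_{\le bj}$ is a nilpotent Lie algebra, and $h\in\mathfrak q_\A$. The elements $u\in\mathfrak q_{\A_f}$ with $u(\Z)\subseteq K$ form an open subgroup. So (A1) gives $h=(h_\infty,u)\cdot\gamma$ with $h_\infty\in\mathfrak q_\R$, $u(\Z)\subseteq K$ and $\gamma\in\mathfrak q$. Thus $\Psi(h(n))=\Psi(h_\infty(n)\Gamma)$, where $h_\infty$ is a polynomial sequence adapted to the fixed filtration $(\fh_\R^{(\lceil i/b\rceil)})_{i\ge1}$.

The averages of this sequence converge as $N-M\to\infty$ (\cite{L}). Suppose that the limit is more than $\varepsilon$ away from $\int\Psi$. For every large $N$, the quantitative Leibman theorem \cite[Theorem 2.9]{GT} then gives a non-zero character $\eta$ with $\eta(\Gamma)\subseteq\Z$ such that, for all $j\ge1$, the coefficient of $\binom nj$ in $\eta\circ h_\infty$ is within $O(N^{-j})$ of an integer. Moreover, $\eta$ lies in a finite set that is independent of $h$ and $N$. Some $\eta$ occurs for infinitely many $N$, and then $\eta\circ h_\infty$ is constant modulo $1$ on $\Z$. Since $\eta(K)\subseteq\widehat\Z$, we have $\ee(\eta(h(n)))=e^{2\pi i\eta(h_\infty(n))}$.
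\end{proof}

Fix a $\Q$-subspace $\W$ of $\A$ such that $\A=\Q\oplus\W$. The next lemma will take the place of a factorization theorem.

\begin{lemma}\label{normal}
Every element of $\fg_\A$ can be written as $h\cdot\gamma$ with $h\in\fg\otimes\W$ and $\gamma\in\fg$.
\end{lemma}

\begin{proof}
We induct on $\dim\fg$. Let $\mathfrak z$ be the centre of $\fg$. By the statement for $\fg/\mathfrak z$, the given element equals $h'\cdot z\cdot\gamma'$ with $h'\in\fg\otimes\W$, $z\in\mathfrak z_\A$ and $\gamma'\in\fg$. Write $z=z_1+z_2$ with $z_1\in\mathfrak z\otimes\W$ and $z_2\in\mathfrak z$, and take $h=h'+z_1$ and $\gamma=z_2+\gamma'$.
\end{proof}

\subsection{Properties of the group of motions}
The group $E$ consists of the rational points of a connected algebraic group over $\Q$, obtained by restriction of scalars from $L$. Let $e$ be its dimension and $E_p$ its group of $\Q_p$-points, i.e., the motions with coefficients in $L\otimes\Q_p=\prod_{v|p}L_v$.

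\begin{lemma}\label{rot}
\begin{itemize}
\item[(i)] For $v\in V\setminus\{0\}$, the vectors $Rv-R'v$, $R,R'\in\SO_d(L)$, span $V$ over $\Q$.
\item[(ii)] For every finite set $S$ of primes, $E$ is dense in $\prod_{p\in S}E_p$.
\item[(iii)] For every prime $p$ there is a polynomial map $\iota_p\colon\Q_p^e\to E_p$ of degree at most $de$ with Zariski dense image.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The span is non-zero and invariant under the $\Q$-algebra generated by $\SO_d(L)$. As $d\ge3$, the signed permutation matrices of determinant $1$ span $M_d(\Q)$. So this algebra is $M_d(L')$, where $L'$ is the subfield generated by the entries of all rotations. For $x\in L$, the numbers $\frac{1-x^2}{1+x^2}$ and $\frac{2x}{1+x^2}$ are such entries, so $x\in L'$. Hence the algebra is $M_d(L)$, which acts irreducibly on $V$.

(ii) By the Cartan--Dieudonn\'e theorem, each element of $\SO_d(L_v)$ is a product of $2d$ reflections. Approximate their normal vectors and the translation part by weak approximation in $L$.

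(iii) The form $x^2+y^2+z^2$ is isotropic over every finite completion $L_v$. For odd $p$ this holds already over $\Q_p$. For $p=2$, the number $-7$ is a square in $\Q_2$ and $\sqrt7\in L$, so $-1$ is a square in $L_v$. Therefore $\mathfrak{so}_3(L_v)\cong\mathfrak{sl}_2(L_v)$ is spanned by nilpotent matrices. Since $\mathfrak{so}_d$ is spanned by its coordinate copies of $\mathfrak{so}_3$, the algebra $\mathfrak{so}_d(L\otimes\Q_p)$ has a $\Q_p$-basis $N_1,\dots,N_{e-D}$ of nilpotent matrices. Let $\iota_p(w,t)$ be the motion with translation part $w$ and rotation part $\prod_l\exp(t_lN_l)$. This map is polynomial, and its differential at $0$ is invertible. So its image contains a non-empty open set, which is Zariski dense because the group is connected.
\end{proof}

Sphericity enters the proof only through the following lemma.

\begin{lemma}\label{sphere}
Let $Q_1,\dots,Q_k\colon V\to\Q$ be homogeneous polynomials of the same degree $j\ge1$. If $\sum_iQ_i(\theta(a_i))=C$ for all $\theta\in E$, then $C=0$.
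\end{lemma}

\begin{proof}
Consider the polynomial functions of degree at most $j$ on $\SO_d(L)$. Under right translation they form a rational representation of a semisimple group over $\Q$, so the constants have an invariant complement. This gives a right invariant linear functional $\mathbb M$ with $\mathbb M(1)=1$.

Since $|a_i|=|a_1|$, a product of two reflections defined over $L$ maps $a_1$ to $a_i$. Hence, with $Q=\sum_iQ_i$, for every $w\in V$ we have
\[
C=\sum_i\mathbb M_R\,Q_i(w+Ra_i)=\mathbb M_R\,Q(w+Ra_1).
\]
The last expression is $Q(w)$ plus terms of lower degree in $w$. So $Q=0$, and then $C=0$.
\end{proof}

\section{Generic motions}\label{s:gen}

Let $\mathcal F_s$ be the space of polynomial functions $E\to\Q$ of degree at most $s$. Let $\mathcal M_s$ be the space of linear functionals on $\mathcal F_s$ that vanish on constants. We write $\delta_\theta$ for evaluation at $\theta$.

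\begin{definition}
A sequence of tuples $\Theta_J=(\theta_{J,1},\dots,\theta_{J,J})\in E^J$ is \emph{generic} if for each $s$ there is $t(s)\in\N$ with the following property. Given $\lambda\in\mathcal M_s$, for all large $J$ and all $I\subseteq[J]$ with $|I|=t(s)$, the functional $\lambda$ is an integer combination of the $\delta_{\theta_{J,i}}-\delta_{\theta_{J,j}}$, $i,j\in I$.
\end{definition}

It is essential that $t(s)$ does not depend on $\lambda$, whose denominator may be arbitrarily large.

\begin{proposition}\label{generic}
Generic sequences exist.
\end{proposition}

\begin{proof}
For each $s$, fix polynomials which together with $1$ form a basis of $\mathcal F_s$, and collect them into a map $\phi_s\colon E\to\Q^{r(s)}$. This identifies $\mathcal M_s$ with $\Q^{r(s)}$ and $\delta_\theta-\delta_{\theta'}$ with $\phi_s(\theta)-\phi_s(\theta')$. The same polynomials define $\phi_s$ on $E_p$. Let $m(s)$ be the number of monomials of degree at most $des$ in $e$ variables. We shall take $t(s)=2m(s)$.

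Fix $J$. Call a family in $E_p$ \emph{$(s,p)$-good} if the $\Z_p$-span of the differences of its images under $\phi_s$ contains $\frac1{J!}\Z_p^{r(s)}$. This is an open condition, since a small perturbation of the generators does not change a $\Z_p$-lattice of full rank.

\smallskip
\textbf{Step 1.} \emph{For each $p$ there are $\theta^p_1,\dots,\theta^p_J\in E_p$ such that, for all $s\le J$, any $m(s)$ of them are $(s,p)$-good.}

Let $\mathbf v_s(\tau)$ be the vector of non-constant monomials of degree at most $des$ in $\tau\in\Q_p^e$. Up to an additive constant, $\phi_s(\iota_p(\tau))=B_s\mathbf v_s(\tau)$ for a linear map $B_s$. This map is onto $\Q_p^{r(s)}$. Otherwise a non-trivial combination of the coordinates of $\phi_s$ would be constant on the image of $\iota_p$, and hence on $E$ by Lemma~\ref{rot}(iii). This is impossible, because $\Q$-valued functions that are independent over $\Q$ remain independent over $\Q_p$.

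Choose $\tau_1,\dots,\tau_J\in\Q^e$ in general position, so that for all $s\le J$ any $m(s)$ of the vectors $\mathbf v_s(\tau_j)$ are affinely independent. Replacing each $\tau_j$ by $p^{-N}\tau_j$ multiplies every coordinate of $\mathbf v_s$ by a positive power of $p^{-N}$. So, for large $N$, the differences of any $m(s)$ of the resulting vectors span over $\Z_p$ a lattice containing any prescribed ball. As $B_s$ is onto, the elements $\theta_j^p=\iota_p(p^{-N}\tau_j)$ have the required property.

\smallskip
\textbf{Step 2.} \emph{Passing to $E$.}

Fix neighbourhoods $U_j^p$ of $\theta_j^p$ within which the conclusion of Step 1 persists. We choose $\theta_j\in E$ and finite sets of primes $S_j$ recursively, starting from $S_1=\{2\}$. Given $S_j$, use Lemma~\ref{rot}(ii) to pick $\theta_j\in E$ lying in $U^p_j$ for all $p\in S_j$. Then form $S_{j+1}$ by adding to $S_j$ every prime $p$ for which some $m(s)$ of $\theta_1,\dots,\theta_j$, with $s\le J$, fail to be $(s,p)$-good. Each such family is $(s,2)$-good, so its differences span $\Q^{r(s)}$, and it fails at only finitely many primes. Thus $S_{j+1}$ is finite.

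Let $s\le J$ and let $I\subseteq[J]$ have $2m(s)$ elements. Split $I$ into its lower half $I_1$ and its upper half $I_2$. If the family indexed by $I_1$ is not $(s,p)$-good, then $p\in S_j$ for all $j\in I_2$, so the family indexed by $I_2$ is $(s,p)$-good. Therefore the group generated by the $\phi_s(\theta_i)-\phi_s(\theta_j)$, $i,j\in I$, contains $\frac1{J!}\Z^{r(s)}$ locally at every prime, and hence globally. We put $\Theta_J=(\theta_1,\dots,\theta_J)$. Every $\lambda\in\mathcal M_s$ lies in $\frac1{J!}\Z^{r(s)}$ for large $J$, so this sequence is generic.
\end{proof}

From now on $(\Theta_J)$ is a fixed generic sequence.

\section{PET induction and seminorm control}\label{s:pet}

\subsection{A bound for one motion}
We need a version of Bergelson's PET induction (\cite{Be}) in which the directions come from a finite set that does not depend on the system.

\begin{lemma}\label{pet}
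Let $q_1,\dots,q_m$ be non-constant polynomials in one variable with coefficients in $V$. Suppose that their pairwise differences are non-constant and that $q_1$ has maximal degree. For every $\varepsilon>0$ there are $\delta>0$, $r\in\N$ and a finite set $\mathcal V\subseteq V\setminus\{0\}$ with the following property. If $f_1,\dots,f_m$ are functions bounded by $1$ on a $V$-system and
\[
\limsup_{N-M\to\infty}\Bigl\|\E_{M\le n<N}\prod_{l=1}^mT_{q_l(n)}f_l\Bigr\|_2>\varepsilon,
\]
then $\nn{f_1}_{\Z v_1,\dots,\Z v_r}>\delta$ for some $v_1,\dots,v_r\in\mathcal V$.
\end{lemma}

\begin{proof}
If all the $q_l$ are linear, with leading coefficients $b_l$, then the left hand side is at most $\nn{f_1}_{\Z b_1,\Z(b_1-b_2),\dots,\Z(b_1-b_m)}$ by \cite[Proposition 1]{H}.

In general, let the weight of the family record, for each degree, the number of distinct leading coefficients of members of that degree. Weights are well ordered by comparing the highest degrees first, and we induct on the weight. Suppose that $\deg q_1\ge2$. Choose a member $q_*$ of least degree, and choose it with a leading term different from that of $q_1$ if this is possible. For $h\in\N$, consider the polynomials
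\[
q_l(n+h)-q_*(n),\qquad q_l(n)-q_*(n),\qquad l\in[m].
\]
Discard the constant ones, and merge those that differ by a constant. The new family has smaller weight: nothing changes above the degree of $q_*$, and one leading coefficient is lost in that degree.

The polynomial $q_1(n+h)-q_*(n)$ is non-constant and has maximal degree in the new family. Indeed, its degree is $\deg q_1$ unless all the $q_l$ have the same leading term, in which case both its degree and the maximal degree are $\deg q_1-1$. Since $\deg q_1\ge2$, for each $l$ there is at most one $h$ for which $q_1(n+h)-q_l(n)$ is constant. So there is $h_0$ such that $q_1(n+h)-q_*(n)$ is not merged with another polynomial when $h\ge h_0$.

Let $u_n=\prod_lT_{q_l(n)}f_l$ and fix an integer $H>2/\varepsilon^2$. By van der Corput's inequality, some $h\in\{h_0,2h_0,\dots,Hh_0\}$ satisfies
\[
\limsup_{N-M\to\infty}|\E_{M\le n<N}\langle u_{n+h},u_n\rangle|>\varepsilon^2/2 .
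\]
Compose with $T_{-q_*(n)}$ and apply the Cauchy--Schwarz inequality. This gives the hypothesis of the lemma for the new family, with $\varepsilon^2/2$ in place of $\varepsilon$ and with $f_1$ attached to $q_1(n+h)-q_*(n)$. Now apply the induction hypothesis to each of the $H$ possible families. We take the union of the sets $\mathcal V$, the least $\delta$ and the largest $r$.
\end{proof}

\subsection{Averaging over the motions}
We turn an average of box seminorms into a single seminorm by iterating Bessel's inequality and then using the pigeonhole principle, as in \cite[Section 5]{DFKS}. Here subgroups of finite index cannot be ignored, since they carry the congruence obstructions. Genericity is what allows us to control them.

\begin{proposition}\label{control}
For every admissible $P$ and $\varepsilon>0$ there are $s\ge2$ and $\delta>0$ with the following property. If $f_1,\dots,f_k$ are functions bounded by $1$ on a $V$-system and $\nn{f_i}_s<\delta$ for some $i$, then
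\[
\limsup_{J\to\infty}\E_{\theta\in\Theta_J}\oE_n\Bigl|\int\prod_{i=1}^kT_{P(n)\theta(a_i)}f_i\,d\mu\Bigr|^2\le\varepsilon .
\]
\end{proposition}

\begin{proof}
By symmetry we consider only $f_1$. Suppose that the inequality fails. If $\theta$ has rotation part $R$, the squared modulus above equals
\[
\int(f_k\otimes\overline{f_k})\prod_{l<k}(T\times T)_{Rq_l(n)}(f_l\otimes\overline{f_l})\,d(\mu\times\mu),\qquad q_l(n):=P(n)(a_l-a_k).
\]
For infinitely many $J$, its upper average over $n$ exceeds $\varepsilon/2$ for a proportion at least $\varepsilon/2$ of the $\theta\in\Theta_J$. We apply Lemma~\ref{pet} to the actions $z\mapsto T_{Rz}\times T_{Rz}$, and then use \eqref{prod} and the pigeonhole principle. This gives $r\in\N$ and $\delta_1>0$, independent of the system, and non-zero $v_1,\dots,v_r\in V$, such that
\[
\E_{j\in[J]}\nn{f_1}_{\Z R_jv_1,\dots,\Z R_jv_r}\ge\delta_1
\]
for infinitely many $J$. Here $R_j$ is the rotation part of $\theta_{J,j}$.

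Choose $b=2^u\ge r\,t(1)$ and put $s=r^b$. After $u$ applications of Proposition~\ref{bessel}, we obtain $\delta>0$, independent of the system, such that
\[
\E_{j_1,\dots,j_b\in[J]}\nn{f_1}_{(\Z R_{j_1}v_{l_1}+\dots+\Z R_{j_b}v_{l_b})_{l_1,\dots,l_b\in[r]}}\ge2\delta .
\]
When $J$ is large, the seminorm is therefore at least $\delta$ for some distinct $j_1,\dots,j_b$.

In each of its $s$ groups, some vector $v\in\{v_1,\dots,v_r\}$ occurs at least $t(1)$ times. The linear map $\mathcal M_1\to V$ sending $\delta_\theta-\delta_{\theta'}$ to $Rv-R'v$ is onto by Lemma~\ref{rot}(i). Fix $m$, and apply genericity to preimages of a basis of $\Lambda_m$. For large $J$, all $s$ groups then contain $\Lambda_m$. Hence $\nn{f_1}_{\Lambda_m,\dots,\Lambda_m}\ge\delta$ for every $m$, which means that $\nn{f_1}_s\ge\delta$.
\end{proof}

\section{Reduction to adelic nilmanifolds}\label{s:nil}

\subsection{Nilfunctions}
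For a nilpotent Lie algebra $\fg$, let
\[
\fp=\fp(\fg):=\sum_{j\ge1}\fg^{(j)}\otimes\Q[V]_{\le j}.
\]
This is a nilpotent Lie algebra of polynomial maps $V\to\fg$. The translations $(S_zg)(z')=g(z+z')$ act on it by automorphisms, so they act continuously on $Y(\fp)$.

\begin{definition}
A bounded measurable function $\varphi$ on a $V$-system is a \emph{nilfunction} if there are $\fg$ and $\Phi\in C(Y(\fg))$ such that, for almost every $x$, some $g\in\fp(\fg)_\A$ satisfies $\varphi(T_zx)=\Phi(g(z))$ for all $z\in V$.
\end{definition}

By taking direct sums of Lie algebras, we see that a continuous function of finitely many nilfunctions is a nilfunction. The lift of a nilfunction to an extension is also one.

We use the inverse theorem of Green, Tao and Ziegler (\cite[Theorem 1.3]{GTZ}). It states that a function on $[N]$ which is bounded by $1$ and has Gowers norm $U^s[N]$ at least $c$ has correlation at least $c'(s,c)>0$ with a sequence $\Phi(b^ny)$. The nilmanifold comes from a finite list, with connected and simply connected groups, and $|\Phi|\le1$. The list and the Lipschitz constant of $\Phi$ depend only on $s$ and $c$.

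\begin{proposition}\label{inverse}
For $s\ge2$ and $\varepsilon>0$ there is $\delta>0$ with the following property. If $f$ is bounded by $1$ on a $V$-system and $\nn f_s\ge\varepsilon$, then on some extension there is a nilfunction $\varphi$, bounded by $1$, with $|\int f\overline\varphi|\ge\delta$.
\end{proposition}

\begin{proof}
The constants $c_i>0$ below depend only on $s$, $\varepsilon$ and $D$. Let $m$ be large, $N=m\cdot m!$ and $B_m=\frac1{m!}[N]^D$. The sets $B_m$ form a F\o lner sequence in $V$. For $x\in X$, define $F_x(z)=1_{B_m}(z)f(T_zx)$ on $\Lambda_m$, and let
\[
U(x)=\sum_{h_1,\dots,h_{s-1}\in\Lambda_m}\Bigl|\sum_{z\in\Lambda_m}\Delta_{h_1}\cdots\Delta_{h_{s-1}}F_x(z)\Bigr|^2\le N^{(s+1)D}.
\]
Put $Q=\frac1{m!}[\lfloor N/2s\rfloor]^D$. If all $h_i$ lie in $Q-Q$, the inner sum is a sum of at least $(N/2)^D$ translates of $\Delta_{h_1}\cdots\Delta_{h_{s-1}}f$ by elements of $\Lambda_m$. Each $h_i$ has at most $|Q|$ representations in $Q-Q$. Hence, by \eqref{pos},
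\[
\int U\,d\mu\ge\Bigl(\frac N2\Bigr)^{2D}|Q|^{s-1}\,\E_{h_i\in Q-Q}\bigl\|\E(\Delta_{h_1}\cdots\Delta_{h_{s-1}}f|\mathcal I(\Lambda_m))\bigr\|_2^2\ge2c_1N^{(s+1)D}.
\]
So $U(x)\ge c_1N^{(s+1)D}$ on a set of measure at least $c_1$.

The linear form $\ell(z)=m!\sum_iz_i(3N)^{i-1}$ maps $B_m$ injectively into $[(3N)^D]$, and it creates no new relations $z_1+z_2=z_3+z_4$ there. It therefore identifies the cubes in $B_m$ with those in $\ell(B_m)$. For $x$ in the above set, the function $F_x\circ\ell^{-1}$, extended by zero to $[(3N)^D]$, thus has Gowers norm at least $c_2$. The inverse theorem gives
\begin{equation}\label{corr}
\operatorname{Re}\,\E_{z\in B_m}f(T_zx)\overline{\Phi(b^{\ell(z)}y)}\ge c_3 .
\end{equation}
By the Arzel\`a--Ascoli theorem, after decreasing $c_3$, we may take the nilmanifold and $\Phi$ from a finite list that is independent of $m$ and $x$.

By (A2), we regard $\Phi$ as a function on $Y(\fg)$. After $y$ is lifted to $\fg_\R$, the map $z\mapsto b^{\ell(z)}y$ belongs to $\fp_\R\subseteq\fp_\A$. We replace $\fg$ by $\fg\oplus\Q$, and we multiply $\Phi$ by a continuous function from $\A/\Q$ onto $[0,1]$. Then the zero sequence also has the form $\Phi(g(z))$.

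Define $\varphi\in C(Y(\fp))$ by $\varphi(g)=\Phi(g(0))$. The function
\[
x\mapsto\max_{g\in Y(\fp)}\operatorname{Re}\,\E_{z\in B_m}f(T_zx)\overline{\varphi(S_zg)}
\]
is non-negative. By \eqref{corr}, for one member of the list and infinitely many $m$, its integral is at least $2c_4$. Using a countable dense subset of $Y(\fp)$, choose a measurable map $x\mapsto g_m(x)$ that comes within $c_4$ of the maximum, and set
\[
\lambda_m=\int\E_{z\in B_m}\delta_{(T_zx,\,S_zg_m(x))}\,d\mu(x).
\]
These measures on $X\times Y(\fp)$ have first marginal $\mu$. Since $Y(\fp)$ is compact, a subsequence converges to a measure $\lambda$ on all test functions $f'\otimes\varphi'$ with $f'\in L^\infty(\mu)$ and $\varphi'$ continuous. The F\o lner property makes $\lambda$ invariant under every $T_z\times S_z$. On this extension $\varphi$ is a nilfunction, and $\operatorname{Re}\int f\overline\varphi\,d\lambda\ge c_4$.
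\end{proof}

\begin{corollary}\label{decomp}
Let $f\colon X\to[0,1]$ be measurable, $s\ge2$ and $\varepsilon>0$. On some extension there is a nilfunction $\varphi$ with values in $[0,1]$ such that $\nn{f-\varphi}_s<\varepsilon$.
\end{corollary}

\begin{proof}
The closure in $L^2$ of the algebra of nilfunctions is $L^2(\mathcal N)$ for some $\sigma$-algebra $\mathcal N$. If $\nn{f-\E(f|\mathcal N)}_s\ge\varepsilon/2$, Proposition~\ref{inverse} gives an extension on which $\|\E(f|\mathcal N)\|_2^2$ is larger by at least $\delta^2$. So after finitely many extensions we have $\nn{f-\E(f|\mathcal N)}_s<\varepsilon/2$. Approximate $\E(f|\mathcal N)$ in $L^2$ by a real nilfunction and truncate it to $[0,1]$. The error is then small in $L^{2^s}$, and hence in $\nn\cdot_s$.
\end{proof}

\subsection{Equidistribution along generic motions}
It remains to treat a single polynomial orbit. The advantage of Lemma~\ref{normal} is that having coefficients in $\W$ is preserved by every rational substitution. We therefore normalize once, before introducing the motions.

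\begin{proposition}\label{orbit}
Let $\Phi\in C(Y(\fg))$ and $g\in\fp(\fg)_\A$. There is $\kappa\in\C$ such that, for every admissible $P$,
\[
\lim_{J\to\infty}\oE_n\Bigl|\E_{\theta\in\Theta_J}\prod_{i=1}^k\Phi\bigl(g(P(n)\theta(a_i))\bigr)-\kappa\Bigr|^2=0 .
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{normal} to $g(0)^{-1}g$, in the subalgebra of $\fp$ formed by the maps vanishing at $0$. We obtain
\[
\Phi(g(z))=\Phi(g(0)\cdot h(z)),\qquad h=h_1+\dots+h_s,
\]
where $h_j$ is homogeneous of degree $j$ with coefficients in $\fg\otimes\W$. Put
\[
\bh_j(\theta):=\bigl(h_j(\theta(a_1)),\dots,h_j(\theta(a_k))\bigr)\in\fg^k\otimes\W .
\]
Let $\fh$ be the smallest subalgebra of $\fg^k$ such that $\bh_j(\theta)\in\fh\otimes\W$ for all $j$ and all $\theta\in E$. The function $\Psi(y_1,\dots,y_k)=\prod_i\Phi(g(0)y_i)$ is continuous on $Y(\fh)$, and the product in the statement equals $\Psi(\bh(n,\theta))$, where
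\[
\bh(n,\theta):=\sum_{j=1}^sP(n)^j\bh_j(\theta).
\]
We take $\kappa=\int_{Y(\fh)}\Psi$, which does not depend on $P$.

\smallskip
\textbf{Claim.} Let $\eta$ be a non-zero character of $\fh$ and let $b\in\N$. There is $j\in[s]$ such that, for large $J$, the function $\theta\mapsto\ee(b\,\eta(\bh_j(\theta)))$ takes each value on fewer than $t(s)$ entries of $\Theta_J$.

\smallskip
To prove the claim, extend $\eta$ to a linear form $(\eta_1,\dots,\eta_k)$ on $\fg^k$. Then
\[
\eta(\bh_j(\theta))=\sum_i(\eta_i\circ h_j)(\theta(a_i)).
\]
Suppose that this is independent of $\theta$ for every $j$. By Lemma~\ref{sphere}, applied to each coordinate in a $\Q$-basis of $\W$, it vanishes for every $j$. Then all the $\bh_j(\theta)$ lie in $(\ker\eta)\otimes\W$, contradicting the minimality of $\fh$.

So $\psi=\eta\circ\bh_j\in\mathcal F_s\otimes\W$ is non-constant for some $j$, and it induces a non-zero linear map $\psi\colon\mathcal M_s\to\W$. As $\W\cap\Q=\{0\}$, there is $\lambda\in\mathcal M_s$ with $\ee(b\psi(\lambda))\ne1$. If $\ee(b\psi(\theta))$ were constant on $t(s)$ entries of $\Theta_J$, with $J$ large, genericity would give $\ee(b\psi(\lambda))=1$. This proves the claim.

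\smallskip
Now fix $P$ and $\varepsilon>0$, and let $\Psi_0=\Psi-\kappa$. Expanding the square gives
\begin{equation}\label{square}
\oE_n\bigl|\E_{\theta}\Psi_0(\bh(n,\theta))\bigr|^2\le\E_{\theta,\theta'\in\Theta_J}\limsup_{N-M\to\infty}\bigl|\E_{M\le n<N}\Psi_0(\bh(n,\theta))\overline{\Psi_0(\bh(n,\theta'))}\bigr| .
\end{equation}
Apply Lemma~\ref{equi} to $\fh\oplus\fh$ and to the function $\Psi_0\otimes\overline{\Psi_0}$, which has integral zero, with degree bound $s\deg P$. We get a finite set $\mathcal H$ of non-zero pairs $(\eta,\eta')$. The term of \eqref{square} indexed by $(\theta,\theta')$ is at most $\varepsilon$ unless, for some $(\eta,\eta')\in\mathcal H$, the sequence
\[
n\mapsto\ee\Bigl(\sum_{j}P(n)^j\bigl(\eta(\bh_j(\theta))+\eta'(\bh_j(\theta'))\bigr)\Bigr)
\]
is constant.

The polynomials $1,P,\dots,P^s$ are linearly independent. So the vectors $(P(n)^j-P(0)^j)_{j\in[s]}$, $n\in\Z$, generate a group containing $b\Z^s$ for some $b\in\N$. For an exceptional pair $(\theta,\theta')$ we therefore have
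\[
\ee\bigl(b\,\eta(\bh_j(\theta))\bigr)\,\ee\bigl(b\,\eta'(\bh_j(\theta'))\bigr)=1\qquad\text{for all }j\in[s].
\]
If $\eta\ne0$ and $J$ is large, the claim shows that for each $\theta'$ this holds for fewer than $t(s)$ entries $\theta$. The case $\eta'\ne0$ is symmetric. Hence \eqref{square} is at most $\varepsilon+\|\Psi_0\|_\infty^2|\mathcal H|\,t(s)/J$ for large $J$, and the result follows.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Dimension at least three}

\begin{proof}[Proof of Theorem~\ref{erg}]
We use the seminorm $\|a\|:=(\oE_n|a(n)|^2)^{1/2}$ on bounded sequences. First let $\varphi$ be a nilfunction with values in $[0,1]$. For almost every $x$, Proposition~\ref{orbit} gives $\kappa(x)$ such that, for every admissible $P$,
\[
\lim_{J\to\infty}\oE_n\Bigl|\E_{\theta\in\Theta_J}\prod_i\varphi(T_{P(n)\theta(a_i)}x)-\kappa(x)\Bigr|^2=0 .
\]
The case $P(n)=n$ expresses $\kappa(x)$ as an iterated limit of measurable functions, so it is measurable. By Jensen's inequality, Fatou's lemma and dominated convergence,
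\begin{equation}\label{nilcase}
\lim_{J\to\infty}\|c_J^\varphi\circ P-\kappa_\varphi\|=0,\qquad\text{where }\kappa_\varphi:=\int\kappa(x)\,d\mu(x).
\end{equation}

For a general $f$, put $\kappa=\limsup_J\limsup_N\E_{n\in[N]}c_J^f(n)$. Fix $P$ and $\varepsilon>0$. Choose $s$ and $\delta$ so that Proposition~\ref{control} holds with $\varepsilon^2$, both for $P$ and for the polynomial $n$. Corollary~\ref{decomp} gives, on an extension, a nilfunction $\varphi$ with values in $[0,1]$ and $\nn{f-\varphi}_s<\delta$. Replacing the $k$ copies of $f$ by $\varphi$ one at a time and using \eqref{nilcase}, we get
\[
\limsup_J\|c_J^f\circ P-\kappa_\varphi\|\le k\varepsilon,\qquad\limsup_J\|c_J^f-\kappa_\varphi\|\le k\varepsilon .
\]
The second bound gives $|\kappa-\kappa_\varphi|\le k\varepsilon$. Hence $\limsup_J\|c_J^f\circ P-\kappa\|\le2k\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

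To deduce Theorem~\ref{main} we need two known results, both uniform in the system.
\begin{itemize}
\item[(U1)] (\cite{FuK,BHMP}) For $\alpha>0$ there is $c(\alpha,k)>0$ such that, for all commuting measure preserving transformations $S_1,\dots,S_k$ and all $B$ with $\mu(B)\ge\alpha$,
\[
\liminf_{N\to\infty}\E_{n\in[N]}\mu(S_1^{-n}B\cap\dots\cap S_k^{-n}B)\ge c(\alpha,k).
\]
\item[(U2)] (\cite[Theorem 2.2 and Lemma 3.5]{FHK}) Let $\nu_{W,b}(n)=\frac{\phi(W)}W\log(Wn+b)$ if $Wn+b$ is prime and $\nu_{W,b}(n)=0$ otherwise, where $\phi$ is Euler's function. Given $\varepsilon>0$, $k$ and $P$, there is $W$ such that
\[
\limsup_{N\to\infty}\bigl|\E_{n\in[N]}(\nu_{W,b}(n)-1)\,C(P(Wn+b))\bigr|\le\varepsilon
\]
for all $b\in[W]$ coprime to $W$ and all sequences $C(n)=\int\prod_{i\le2k}S_i^nf_i\,d\mu$, with commuting invertible measure preserving $S_i$ and $|f_i|\le1$.\footnote{This rests on the Gowers uniformity of the primes, due to Green, Tao and Ziegler.}
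\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}]
Normalize $F$ as in Section~\ref{strategy}, and let $\alpha=\mathsf m(A)>0$. On $X=\{0,1\}^V$ consider the shift action and the set $B=\{\omega:\omega(0)=1\}$. Push $\mathsf m$ forward to cylinder sets by the map $x\mapsto(1_A(x+z))_{z\in V}$. This defines an invariant probability measure $\mu$ with
\begin{equation}\label{corresp}
\mu\Bigl(\bigcap_{z\in S}T_z^{-1}B\Bigr)=\mathsf m\Bigl(\bigcap_{z\in S}(A-z)\Bigr)\qquad\text{for all finite }S\subseteq V .
\end{equation}
Apply Theorem~\ref{erg} to $f=1_B$. By (U1) and the case $P(n)=n$, we have $\kappa\ge c(\alpha,k)>0$.

Let $C_J=(c_J^f-\kappa)^2$. If $n\in Z$, then $c_J^f(P(n))=0$ for all $J$ by \eqref{corresp}. So
\[
\kappa^21_Z(n)\le C_J(P(n)).
\]
Taking $\oE_n$ and letting $J\to\infty$ shows that $Z$ has upper Banach density zero.

The sequence $C_J$ is a linear combination of sequences as in (U2), on $X\times X$, with coefficients of total absolute value at most $4$. Given $\varepsilon>0$, take $W$ from (U2). For $b\in[W]$ coprime to $W$,
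\[
\kappa^2\limsup_{N\to\infty}\E_{n\in[N]}\nu_{W,b}(n)1_Z(Wn+b)\le\oE_nC_J(P(Wn+b))+4\varepsilon .
\]
The polynomial $P(Wn+b)$ is admissible and $W$ does not depend on $J$. So the first term on the right tends to $0$ as $J\to\infty$. Averaging over $b$, we obtain
\[
\limsup_{N\to\infty}\frac1N\sum_{p\le N,\ p\in Z}\log p\le\frac{4\varepsilon}{\kappa^2}.
\]
As $\varepsilon$ is arbitrary, the prime number theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{char}]
By Theorem~\ref{main}, (i) implies the other three statements. For the converse we use the spherical colourings of \cite{E}. If $F=\{a_1,\dots,a_k\}$ is not spherical, then $|x|^2$ does not agree on $F$ with an affine function. So there are real numbers $c_i$ with
\[
\sum c_i=0,\qquad\sum c_ia_i=0,\qquad\sum c_i|a_i|^2=1 .
\]
Every congruent copy $x_1,\dots,x_k$ of $nF$ then satisfies $\sum_ic_i(|x_i|^2-|x_1|^2)=n^2$. Colour $x$ by the residues of $\lfloor kc_i|x|^2\rfloor$, $i\in[k]$, modulo $8k$. In a monochromatic copy, each summand is at distance less than $1/k$ from $8\Z$. Hence $8$ divides $n^2$, so $4$ divides $n$. This refutes (ii) and (iii), and also (iv) for $P(n)=2n+1$.
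\end{proof}

\subsection{Dimension two}
We identify $\R^2$ with $\C$.

\begin{proof}[Proof of Theorem~\ref{plane}(i)]
Choose a field isomorphism between $\C$ and $\overline{\Q}_2$, and let $\mathfrak m$ be the maximal ideal of the resulting valuation ring. The extension $\Q_2(i)/\Q_2$ is totally and wildly ramified. So the wild inertia group contains an automorphism $\sigma$ with $\sigma(i)=-i$. Like every element of that group, it satisfies $\sigma(z)/z\in1+\mathfrak m$ for all $z\ne0$.

Put $q(z)=z\,\sigma(\overline z)$ and $c=1/(1-i)$. Since $z\mapsto\sigma(\overline z)$ is $\Q(i)$-linear, expanding gives
\begin{equation}\label{ident}
q(z)=c\,\bigl(q(x+z)-q(x)\bigr)+ic\,\bigl(q(x+iz)-q(x)\bigr).
\end{equation}
If $|z|$ is an odd integer, then $q(z)=|z|^2\sigma(\overline z)/\overline z\in1+\mathfrak m$.

The element $1$ has order $2$ in the group $\C/\mathfrak m$, so there is an additive map $\psi\colon\C\to\R/\Z$ with $\psi(\mathfrak m)=0$ and $\psi(1)=1/2$. Divide $\R/\Z$ into four equal half-open arcs, and colour $x$ by the arcs containing $\psi(cq(x))$ and $\psi(icq(x))$. If $x$, $x+z$ and $x+iz$ have the same colour, \eqref{ident} gives $\psi(q(z))\ne1/2$. So $|z|$ is not an odd integer.
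\end{proof}

For part (ii) we use a theorem of Frantzikinakis and Kuca (\cite{FK}). Let $S_1,S_2$ be commuting invertible measure preserving transformations, and let $p_1,p_2\in\Z[n]$ be linearly independent with zero constant terms. Then the $L^2$ limit of $\E_{n\in[N]}S_1^{p_1(n)}f_1\cdot S_2^{p_2(n)}f_2$ is unchanged if each $f_i$ is replaced by its projection onto the rational Kronecker factor of $S_i$.

\begin{proof}[Proof of Theorem~\ref{plane}(ii)]
Let $K=\overline\Q$ and $U=\{u\in K:|u|=1\}$. Construct a measure on $\{0,1\}^K$ as in \eqref{corresp}. Average its images under the rotations in a F\o lner sequence of $U$, and let $\mu$ be a weak limit point.\footnote{Rotation invariant spectral measures on the dual of $\overline\Q$ are studied in \cite{O1}. We prove directly the one property that we need.} Then $\mu$ is invariant under translations and rotations, and $\mu(B)>0$. If $\mu(\bigcap_{z\in S}T_z^{-1}B)>0$ for a finite set $S$, then the given large set contains a congruent copy of $S$.

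The spectral measure $\rho$ of $f=1_B$ on $\widehat K$ is $U$-invariant. We claim that $\rho\{\chi:\chi(1)=\zeta\}=0$ for every root of unity $\zeta$ of order $b\ge2$. Suppose not, and choose $u\in U$ with $u+u^{-1}=1/b$. Furstenberg's multiple recurrence theorem (\cite{Fu}), applied to the action of $u$ on $(\widehat K,\rho)$, gives $j\ge1$ and $\chi$ with
\[
\chi(u^{-j})=\chi(1)=\chi(u^j)=\zeta .
\]
Now $u^j+u^{-j}$ is a monic integer polynomial of degree $j$ in $1/b$. So $b^j(u^j+u^{-j})$ is an integer congruent to $1$ modulo $b$. Evaluating $\chi$ at this number in two ways gives $\zeta=\zeta^{2b^j}=1$, a contradiction.

Thus the projection of $f$ onto the rational Kronecker factor of $T_1$ is $\E(f|\mathcal I(\Z))$. By rotation invariance, the analogous statement holds for $T_\omega$, where $\omega=e^{2\pi i/3}$. The theorem of \cite{FK}, applied to $T_1f$ and $T_{-\omega}f$ with the polynomials $4n$ and $4n^2$, yields
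\[
\lim_{N\to\infty}\E_{n\in[N]}\int f\cdot T_{4n+1}f\cdot T_{(4n^2-1)\omega}f\,d\mu=\int f\cdot\E(f|\mathcal I(\Z))\cdot\E(f|\mathcal I(\Z\omega))\,d\mu .
\]
The right hand side is positive, because both conditional expectations are positive almost everywhere on $B$. So the large set contains a congruent copy of $\{0,\,4n+1,\,(4n^2-1)\omega\}$ for some $n\in\N$. This triangle has the odd side lengths $4n+1$, $4n^2-1$ and $4n^2+2n+1$.
\end{proof}

\section{Potential future directions}\label{s:future}

We end with three problems that our arguments do not settle. First, the average over $n$ is indispensable in Lemma~\ref{pet}, so we obtain almost all dilates and not all large ones.

\begin{problem}
In Theorem~\ref{main}, is the set $Z$ always finite?
\end{problem}

Second, the algebraicity of $F$ makes $V$ finite dimensional, which is used in Sections~\ref{s:gen}--\ref{s:nil}. Without it, sphericity should not be expected to suffice, since some concyclic sets are not Euclidean Ramsey (\cite{P}).

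\begin{problem}
Does Theorem~\ref{main} hold for every non-degenerate simplex in $\R^d$, $d\ge3$? Does it hold for every Euclidean Ramsey set?
\end{problem}

Finally, the colouring in Theorem~\ref{plane}(i) depends on the ramification of $2$ in $\Q(i)$. This suggests that in the plane the answer to Question~\ref{q} involves the arithmetic of the configuration.

\begin{problem}
Which algebraic concyclic sets have a monochromatic odd dilate in every finite colouring of the plane? Is the unit equilateral triangle one of them?
\end{problem}

\end{document}
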